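\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Beyond Chebyshev Bounds for Closest Pair and\\ Symmetric Gaussian Kernel Density Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fastest known algorithms for finding close pairs among $n$ points, in dimension $c\log n$ or up to a factor $1+\eps$, are built from Chebyshev polynomials. They take time $n^{2-\sigma}$, where $\sigma$ is roughly a fixed power of $1/c$ or of $\eps$. For pairs drawn from a single point set, we improve this dependence exponentially:
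\begin{itemize}
\item The exact Euclidean closest pair in dimension $c\log n$ can be found in time $n^{2-\Omega(1/\log^4 c)}$. Even for Boolean points, the previous bound was $n^{2-\tilde\Omega(1/\sqrt c)}$.
\item A $(1+\eps)$-approximate closest pair in dimension $n^{o(1)}$ can be found in time $n^{2-\Omega(1/\log^4(1/\eps))}$. The previous bound was $n^{2-\tilde\Omega(\eps^{1/3})}$.
\item For points of squared diameter $\kappa\log n$ in dimension $n^{o(1)}$, the Gaussian kernel density at all of the points can be estimated in time $n^{2-\Omega(1/\log^4\kappa)}$, with error far below the average leave-one-out density.
\end{itemize}
The main ingredient is a dimension-free dichotomy for point sets in which almost all inner products are at most $\alpha$. Either a high moment of the inner products is exponentially smaller than this bound allows, or many of the points lie in a ball whose squared radius is smaller by $\alpha/4$.
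\end{abstract}

\section{Introduction}

Many algorithms for high-dimensional point sets replace a function of the distance by a polynomial, and then evaluate that polynomial on all pairs using fast linear algebra. Their speed is governed by the degree. We compare such algorithms by the following quantity.

\begin{definition}
An algorithm on $n$ points has \emph{saving} $\sigma$ if it runs in time $O(n^{2-\sigma})$.
\end{definition}

Aggarwal and Alman~\cite{AA22} determined the degree needed to approximate $e^{-x}$ on $[0,B]$ and applied it to Gaussian kernel density estimation. They asked how the complexity of that problem behaves in the critical regime, where the squared diameter is $\kappa\log n$ for a constant $\kappa$. They recalled two benchmarks in dimension $c\log n$. Orthogonal Vectors has saving $\Omega(1/\log c)$~\cite{AWY15}, whereas Hamming nearest neighbors is only known to have saving $\tilde\Omega(1/\sqrt c)$~\cite{ACW16}. The second bound comes from the Chebyshev polynomials.

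We show that distance problems on a single point set behave like the first benchmark, up to the power of the logarithm. Throughout, $c,\eps,\eta,\beta,\kappa$ are constants and $n\to\infty$. Constants hidden in exponents are absolute, and algorithms succeed with probability $1-O(1/n)$.

\begin{theorem}[Closest pair]\label{thm:cp}
Let $x_1,\dots,x_n\in\R^m$.
\begin{enumerate}
\item If $m\le c\log n$ with $c\ge2$, then a pair $i\ne j$ minimizing $\|x_i-x_j\|$ can be found in time $O\big(n^{2-\Omega(1/\log^4c)}\big)$.
\item For any $m$ and $\eps\in(0,\frac12)$, a pair whose distance is within a factor $1+\eps$ of the minimum can be found in time $O\big(nm\log n+n^{2-\Omega(1/\log^4(1/\eps))}\big)$.
\end{enumerate}
\end{theorem}

Both parts follow from a more general statement. If pairs below some distance are rare, then we can list them, together with all pairs at or slightly above that distance.

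\begin{theorem}[Listing near pairs]\label{thm:list}
There is an absolute constant $C$ with the following property. Let $c\ge2$ and $\eta\in(0,\frac12]$. Suppose we are given $x_1,\dots,x_n\in\R^m$ with $m\le c\log n$, and $r>0$ such that at most $n^{2-\eta}$ pairs $(i,j)\in[n]^2$ have $\|x_i-x_j\|<r$. Then all pairs with
\[
\|x_i-x_j\|^2\le\big(1+(\eta/c)^C\big)r^2
\]
can be listed in time $O\big(n^{2-\Omega(\eta/\log^4(c/\eta))}\big)$.
\end{theorem}

\begin{remark}\label{rem:scope}
It is essential to our proof that both points of a pair come from the same set. We obtain no improvement for bichromatic closest pair, or for kernel density estimation with arbitrary query points. In particular, we address the question of~\cite{AA22} only for the symmetric version of their problem (Section~\ref{sec:kde}).
\end{remark}

\textbf{Previous bounds.} Classical closest pair algorithms take time $2^{O(m)}n\log n$ or less~\cite{BS76,Rab76}, which gives no saving when $c$ is large. For Boolean points, Alman and Williams~\cite{AW15} obtained saving $\tilde\Omega(1/c)$, and Alman, Chan and Williams~\cite{ACW16} obtained $\tilde\Omega(1/\sqrt c)$. For the $(1+\eps)$-approximate problem, locality-sensitive hashing has saving $\Omega(\eps)$~\cite{IM98}. Valiant~\cite{Val15} improved this to $\Omega(\sqrt\eps)$, and~\cite{ACW16} improved it to $\tilde\Omega(\eps^{1/3})$; see also~\cite{ACW20}. These algorithms also solve the bichromatic problem, but to our knowledge nothing better was known for a single set.

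\medskip
\textbf{Previous methods.} The algorithms of~\cite{Val15,ACW16} choose, without looking at the data, a polynomial that is large on near pairs and small on the others. They sum it over blocks of pairs by matrix multiplication. A polynomial that separates two values at relative gap $\eps$, while staying bounded on the rest of the range, needs degree of order $\eps^{-1/2}$. Random sampling in~\cite{ACW16} lowers the exponent to $1/3$.

Data-dependent hashing~\cite{AR15} instead looks for dense spherical caps and recenters the points in them. If many points have inner product $\alpha$ with a given unit vector, this reduces their squared radius by $\alpha^2$. Halving $\alpha$ in this way takes about $1/\alpha$ rounds, so the loss is again polynomial.

\medskip
\textbf{Our methods.} We also recenter, but we gain $\alpha/4$ per round instead of $\alpha^2$. After $O(\log c)$ rounds, the monomial $\ip xy^k$ already separates the near pairs from almost all others. The algorithm of Valiant~\cite{Val15} (see also~\cite{KKK18}) then lists them.

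The larger gain comes from a convexity inequality for the moments of $\ip xy$. Its proof has two steps. The first projects two copies of a moment tensor onto the symmetric subspace, as in the product test of Harrow and Montanaro~\cite{HM13}. The second is the sifting argument of Kelley and Meka~\cite{KM23}, in the form used for grid norms by Kelley, Lovett and Meka~\cite{KLM24}. Positivity of the moments is the usual tool for bounding spherical codes~\cite{Wel74,KL78}. Our final step averages many neighbors, much as in work on equiangular lines~\cite{BDKS18}.

\subsection{Geometric Application}

An algorithm cannot list more pairs than its running time. Theorem~\ref{thm:list} therefore bounds the number of contacts in a packing of equal balls.

\begin{corollary}\label{cor:contacts}
Let $c\ge2$. Among any $n$ distinct points in dimension at most $c\log n$, the minimum distance occurs $O\big(n^{2-\Omega(1/\log^4c)}\big)$ times.
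\end{corollary}

Known reductions from bichromatic closest pair to closest pair use point sets with many minimum distances~\cite{DKL19,KM20}. By Corollary~\ref{cor:contacts}, arbitrarily large sets with $n^{2-\eta}$ minimum distances can exist in dimension $c\log n$ only if $c\ge\exp(\Omega(\eta^{-1/4}))$.

\subsection{Gaussian Kernel Density Estimation}\label{sec:kde}

We consider the batch problem of~\cite{AA22} when the queries are the data points themselves. This is the setting of leave-one-out density estimation, and of computing degrees in a kernel graph. We measure the error against the average off-diagonal entry of the kernel matrix, however small that is.

\begin{problem}[Symmetric Batch Gaussian KDE]\label{prob:kde}
The input consists of $x_1,\dots,x_n\in\R^m$, weights $w\in[-1,1]^n$, and $\delta\in[n^{-1/5},1]$. Let $K[i,j]=e^{-\|x_i-x_j\|^2}$, and let $\mu$ be the average of $K[i,j]$ over $i\ne j$. Output $v\in\R^n$ with $\|Kw-v\|_\infty\le\delta\mu n$.
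\end{problem}

For weights of absolute value $1$, this is the guarantee of~\cite{AA22} with additive error $\delta\mu$. In particular, it determines $\sum_{i\ne j}K[i,j]$ up to a factor $1\pm\delta$.

\begin{theorem}\label{thm:kde}
Problem~\ref{prob:kde} can be solved in the following times.
\begin{enumerate}
\item If $\mu\ge n^{-\beta}$ for a given $\beta\ge2$, in time $O\big(m\cdot n^{2-\Omega(1/\log^4\beta)}\big)$.
\item If $m\le c\log n$ with $c\ge2$, in time $O\big(n^{2-\Omega(1/\log^4c)}\big)$, with no assumption on $\mu$.
\end{enumerate}
\end{theorem}

\subsubsection{Comparison with prior work.}
The polynomial method of~\cite{AA22} is subquadratic only when its rank bound is below $n$, which fails for large $\beta$ and $c$. The hashing algorithm of Charikar, Kapralov, Nouri and Siminelakis~\cite{CKNS20} takes time about $n\delta^{-2}\mu^{-0.173}$, which gives no saving once $\beta\ge6$. The kernel sum algorithms of~\cite{BIMW21,SSX25} count the diagonal of $K$, so their error exceeds ours when $\mu\ll1/n$. For large $\beta$, the only earlier approach we know combines sampling with near neighbor search at accuracy about $1/\beta$. By the bounds above, its saving is a negative power of $\beta$.

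\subsubsection{Lower bounds.}
Karthik and Manurangsi~\cite{KM20} showed that closest pair has no fixed saving in all polylogarithmic dimensions. They also showed that, for large $c$ and small $\eps$, its approximate version needs time close to $n^{3/2}$ in dimension $c\log n$. These bounds, like those of~\cite{Rub18,AA22} for two sets, are usually stated under SETH but only use the Orthogonal Vectors conjecture. The distinction matters in view of the recently announced refutations of ETH (see~\cite{KKN26}). We do not know whether the saving in Theorem~\ref{thm:cp} must tend to $0$ as the constant $c$ grows.

\subsubsection{Critical regime behavior.}
If the squared diameter is at most $\kappa\log n$, then $\mu\ge n^{-\kappa}$. So in every dimension $n^{o(1)}$, the symmetric problem has saving $\Omega(1/\log^4\kappa)$ for $\kappa\ge2$. Its exponent can thus approach $2$ only at a polylogarithmic rate in $\kappa$, although the degree of the best polynomial approximation grows like a power of $\kappa$.

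\section{Proof Overview}\label{sec:overview}

Scale the points so that almost all distances are at least $1$. If the points lie on a sphere of radius $R$ about the origin, then almost all inner products are at most $R^2-\frac12$, and the pairs we seek are those that reach this value. We study the inner products through their moments.

\begin{definition}
For finitely supported probability measures $\nu,\nu'$ on $\R^m$ and an integer $j\ge0$, let
\[
M_j(\nu,\nu')=\E_{x\sim\nu,\,y\sim\nu'}\ip xy^j,\qquad M_j(\nu)=M_j(\nu,\nu).
\]
\end{definition}

If almost all inner products are at most $\alpha$, then $M_k\le4\alpha^k$ for even $k$ (Fact~\ref{fact:upper}). If $M_k$ is exponentially smaller than this, then inner products close to $\alpha$ are rare, and the monomial $\ip xy^k$ detects them. Our main technical result says that otherwise we can shrink the sphere.

\begin{proposition}\label{prop:main}
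Let $L\ge10$ and $\alpha\in[e^{-L},1]$, and let $k$ be even and sufficiently large in terms of $L$. Set
\[
\gamma=\frac1{4000L},\qquad \xi=\exp(-3000L^2k).
\]
Let $\pi$ be the uniform measure on a finite multiset $X$ in the unit ball of $\R^m$, and suppose that $\Pr_{x,y\sim\pi}[\ip xy>\alpha]\le\xi$. Then at least one of the following holds.
\begin{enumerate}
\item $M_k(\pi)<(e^{-\gamma}\alpha)^k$.
\item There is a point $z$ such that $\Pr_{x\sim\pi}\big[\|x-z\|^2\le1-\alpha/4\big]\ge\xi$.
\end{enumerate}
One can test the first alternative, and find $z$ if it fails, in expected time $|X|\binom{m+6k}{6k}^2e^k\,\poly(m,k)$.
\end{proposition}

Here is the idea. Suppose that $M_j^{1/j}$ is close to $\alpha$. Choose about $1/\alpha$ points $y_b$ at random. The points $x$ having inner product near $\pm\alpha$ with all of them have probability about $\alpha^{j/\alpha}$ or more. A signed average of the $y_b$ has length $O(\sqrt\alpha)$ and inner product near $\alpha$ with many such $x$, so it provides a good center. For $j=k$ this probability is far too small. It is acceptable once $j$ is below $\alpha k$, so we need to lower the order of the moment without lowering $M_j^{1/j}$ by much.

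Write $a(j)=M_j^{1/j}$. We prove an inequality that roughly reads
\[
a(j)^2\le a(2j)\cdot a'(j/2),
\]
where $a'$ refers to the measure reweighted by $\ip xy^\ell$ for a suitable point $y$ and exponent $\ell$. In other words, if reweighting is allowed, then $\log a(j)$ is convex in $\log j$. This function is almost flat near $j=k$, since it is increasing and bounded by about $\log\alpha$. By convexity it remains almost flat at smaller orders. The inequality loses no constant factor, which lets us halve the order $O(L)$ times. We make this precise in Section~\ref{sec:dichotomy}, by comparing $\log a(j)$ with a strictly concave function of $\log j$.

In Section~\ref{sec:apps} we take $L=\Theta(\log(c/\eta))$. Each use of the second alternative reduces $R^2-\frac12$ by a constant factor. In dimension $c\log n$ this quantity cannot fall below $e^{-L}/2$, so the first alternative holds after $O(L)$ rounds. These rounds retain a fraction $\exp(-O(L^3k))$ of the points, so we can afford $k\approx\eta\log n/L^3$. The resulting saving is about $\gamma k/\log n\approx\eta/L^4$.

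\section{Preliminaries}

\subsection{Notation}

Norms are Euclidean, logarithms are natural, and $0^0=1$. We write $\nu'\le A\nu$ if $\nu'(x)\le A\nu(x)$ for every $x$. Point sets are indexed multisets.

We count arithmetic operations and comparisons on real numbers. We also allow exponentials, logarithms, random sampling, and rounding, the last only to assign points to buckets.

\subsection{Moments}

Let $\psi_j(\nu)=\E_{x\sim\nu}\,x^{\otimes j}$. Then $M_j(\nu,\nu')=\ip{\psi_j(\nu)}{\psi_j(\nu')}$, and so for every $j$,
\begin{equation}\label{eq:cs}
M_j(\nu)\ge0,\qquad M_j(\nu,\nu')\le\sqrt{M_j(\nu)M_j(\nu')}.
\end{equation}

\begin{fact}\label{fact:upper}
Let $\nu$ be supported in the unit ball, let $\alpha\in(0,1]$, and let $j$ be even. If $\Pr_{x,y\sim\nu}[\ip xy>\alpha]\le\alpha^{j+1}$, then $M_j(\nu)\le4\alpha^j$.
\end{fact}

\begin{proof}
Let $\rho=\ip xy$, with positive and negative parts $\rho_+$ and $\rho_-$. Since $j+1$ is odd and $M_{j+1}(\nu)\ge0$, we have $\E\rho_-^{j+1}\le\E\rho_+^{j+1}\le2\alpha^{j+1}$. Hence $\E|\rho|^j\le(4\alpha^{j+1})^{j/(j+1)}\le4\alpha^j$.
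\end{proof}

\begin{fact}[Welch~\cite{Wel74}]\label{fact:welch}
If $\|x\|^2\ge\frac12$ on the support of $\nu$, and $k$ is even, then $M_k(\nu)\ge2^{-k}\binom{m+k/2}{k/2}^{-1}$.
\end{fact}

\begin{proof}
The positive semidefinite matrix $\E\,x^{\otimes k/2}(x^{\otimes k/2})^\top$ has rank at most $\binom{m+k/2}{k/2}$ and trace at least $2^{-k/2}$. The trace of its square is $M_k(\nu)$. Apply Cauchy--Schwarz to its eigenvalues.
\end{proof}

\subsection{Algorithmic Tools}

\begin{fact}[Coppersmith~\cite{Cop82}]\label{fact:mm}
If $N\le q^{0.17}$, then a $q\times N$ matrix and an $N\times q$ matrix can be multiplied with $q^{2+o(1)}$ arithmetic operations.
\end{fact}

\begin{fact}[Johnson and Lindenstrauss~\cite{JL84}]\label{fact:jl}
Let $\zeta\in(0,\frac12)$. With probability $1-O(1/n)$, a suitably scaled Gaussian matrix with $O(\zeta^{-2}\log n)$ rows preserves all squared distances among $n$ given points up to factors in $[1-\zeta,1+\zeta]$.
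\end{fact}

\section{The Dichotomy for Moments}\label{sec:dichotomy}

In this section we prove Proposition~\ref{prop:main}. All measures are supported on $X$. Statements that hold ``for large $k$'' require $k$ to be large in terms of $L$ only.

\subsection{From Moments to Four-Cycles}

Fix a measure $\nu$ and an even $j\ge2$. For $0\le i\le j$, let $x,x',y,y'\sim\nu$ be independent, and set
\[
Q_i=\E\Big[\ip xy^i\ip{x'}{y'}^i\ip x{y'}^{j-i}\ip{x'}y^{j-i}\Big],\qquad w_i=\binom ji^2\Big/\binom{2j}j.
\]
The $w_i$ sum to $1$. Let $D(t)=t\log(2t)+(1-t)\log(2-2t)\ge0$. The bounds $\binom ji\le2^je^{-jD(i/j)}$ and $\binom{2j}j\ge4^j/(2j+1)$ give
\begin{equation}\label{eq:w}
w_i\le(2j+1)\,e^{-2jD(i/j)}.
\end{equation}

\begin{lemma}\label{lem:sym}
We have $\displaystyle M_j(\nu)^4\le(1+j^2)\,M_{2j}(\nu)\sum_{i\text{ even}}w_iQ_i$.
\end{lemma}

\begin{proof}
Write $\psi_j=\psi_j(\nu)$. Let $\Pi$ be the average of all permutations of $2j$ tensor factors. This is an orthogonal projection, and it fixes $\psi_{2j}$. By Jensen's inequality,
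\[
M_j(\nu)^2=\big(\E\ip{x^{\otimes j}}{\psi_j}\big)^2\le\E\ip{x^{\otimes j}}{\psi_j}^2=\ip{\psi_{2j}}{\psi_j\otimes\psi_j}=\ip{\psi_{2j}}{\Pi(\psi_j\otimes\psi_j)}.
\]
Cauchy--Schwarz now gives $M_j(\nu)^4\le M_{2j}(\nu)\ip{\psi_j\otimes\psi_j}{\Pi(\psi_j\otimes\psi_j)}$.

A random permutation of $y^{\otimes j}\otimes y'^{\otimes j}$ puts exactly $i$ copies of $y$ in the first $j$ positions with probability $w_i$. Its inner product with $x^{\otimes j}\otimes x'^{\otimes j}$ is then the product defining $Q_i$. Thus
\[
\ip{\psi_j\otimes\psi_j}{\Pi(\psi_j\otimes\psi_j)}=\sum_iw_iQ_i.
\]
For even $i$ we have $Q_i\ge0$. For odd $i$ and real $U,W$ we have
\[
|U^iW^{j-i}|\le\tfrac12\big(U^{i-1}W^{j-i+1}+U^{i+1}W^{j-i-1}\big),
\]
so $Q_i\le\frac12(Q_{i-1}+Q_{i+1})$. Since $w_i\le j^2w_{i\pm1}$, the odd terms sum to at most $j^2$ times the even terms.
\end{proof}

We bound $Q_i$ by moments of reweighted measures. For $y\in X$ and even $\ell\ge0$, let $Z_{y,\ell}=\E_{x\sim\nu}\ip xy^\ell$, and when this is positive, let
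\[
\nu_{y,\ell}(x)=\nu(x)\ip xy^\ell/Z_{y,\ell}.
\]
Let $\mathcal T(\nu,j)$ be the set of measures $\nu_{y,\ell}$ with $\ell\le j$ and $Z_{y,\ell}\ge p$, where $p=(\alpha/4)^{2j}$. This set contains $\nu$, by taking $\ell=0$. Each of its members $\nu'$ satisfies
\begin{equation}\label{eq:density}
\nu'\le p^{-1}\nu\le e^{3Lj}\nu.
\end{equation}
Let $\Lambda_i$ be the maximum of $M_i(\nu')$ over $\nu'\in\mathcal T(\nu,j)$.

\begin{lemma}\label{lem:sift}
For even $i$ with $0\le i\le j$, we have $Q_i\le\Lambda_i^2\Lambda_{j-i}^2+4p$.
\end{lemma}

\begin{proof}
The four factors in $Q_i$ take values in $[0,1]$, and they correspond to the edges of a four-cycle. Let $P_t$ be the expected product of the first $t$ factors, so that $P_0=1$ and $P_4=Q_i$.

Suppose the $t$-th factor is $\ip uv^h$, where $u,v$ are two of the four random points and $h\in\{i,j-i\}$. Fix the other two points. Each of $u,v$ lies on only one other edge. So the product of the first $t-1$ factors equals $b\,f(u)g(v)$, where $b\in[0,1]$ is fixed, and each of $f,g$ has the form $\ip{\cdot}y^\ell$ with $y\in X$ and $\ell\in\{0,i,j-i\}$.

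If $\E f<p$ or $\E g<p$, then $\E[f(u)g(v)\ip uv^h]\le p$. Otherwise the measures $f\nu/\E f$ and $g\nu/\E g$ belong to $\mathcal T(\nu,j)$, and \eqref{eq:cs} gives
\[
\E\big[f(u)g(v)\ip uv^h\big]\le\Lambda_h\,\E f\,\E g.
\]
Averaging over the fixed points yields $P_t\le\Lambda_hP_{t-1}+p$. Since $\Lambda_h\le1$, the lemma follows.
\end{proof}

\subsection{Lowering the Order}

Call $\nu$ \emph{admissible} if $\nu\le\exp(1200L^2k)\,\pi$. For such a measure,
\[
\Pr_{x,y\sim\nu}[\ip xy>\alpha]\le\exp(2400L^2k)\,\xi\le\alpha^{4k+1}.
\]
By Fact~\ref{fact:upper}, therefore,
\begin{equation}\label{eq:adm}
M_j(\nu)\le4\alpha^j\qquad\text{for admissible $\nu$ and even $j\le4k$.}
\end{equation}

Define
\[
F(u)=4\gamma\Big(u-\frac{u^2}{10L}\Big),\qquad s=\frac{2\gamma}{25L},\qquad
V(\nu,j)=\frac{\log M_j(\nu)}j-\log\alpha-F\Big(\log\frac jk\Big).
\]
The function $F$ is concave and $F(0)=0$. For $u\in[-3L,2]$, direct calculation shows that
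\begin{equation}\label{eq:F}
3.6\gamma\le F'(u)\le8\gamma,\qquad F(u)\ge-0.004,\qquad 2F(u)-F(u+\log2)-F(u-\log2)\ge4s.
\end{equation}
Indeed, the last expression equals $4\gamma(\log2)^2/(5L)$.

\begin{lemma}\label{lem:step}
Let $k$ be large, and let $j\in[ke^{-2L},2k]$ be even. Suppose that $V(\nu,j)\ge-\gamma$ and that every measure in $\mathcal T(\nu,j)$ is admissible. Then there are $\nu'\in\mathcal T(\nu,j)$ and an even $j'\in[j/4,2j]$ such that $V(\nu',j')\ge V(\nu,j)+s$.
\end{lemma}

\begin{proof}
Suppose not. Write $V=V(\nu,j)$ and $u=\log(j/k)$, and set
\[
T=\alpha\exp\big(V+s+F(u-\log2)\big).
\]
Then $T\ge0.99\alpha$ by \eqref{eq:F}. Our supposition, applied to $(\nu,2j)$, together with the last part of \eqref{eq:F}, gives
\begin{equation}\label{eq:lower}
\frac{M_j(\nu)^4}{M_{2j}(\nu)}\ge\alpha^{2j}\exp\Big(2j\big(V-s+2F(u)-F(u+\log2)\big)\Big)\ge e^{4sj}\,T^{2j}.
\end{equation}

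We now bound the terms in Lemma~\ref{lem:sym}. Let $i$ be even and $t=i/j$. First suppose that $t\in[\frac14,\frac34]$. Our supposition gives
\[
\Lambda_i^2\Lambda_{j-i}^2\le\alpha^{2j}\exp\Big(2j\big(V+s+tF(u+\log t)+(1-t)F(u+\log(1-t))\big)\Big).
\]
The concave function $F$ lies below its tangent at $u-\log2$, whose slope is in $(0,1)$. Hence
\[
tF(u+\log t)+(1-t)F(u+\log(1-t))\le F(u-\log2)+D(t).
\]
With \eqref{eq:w}, this shows that $w_i\Lambda_i^2\Lambda_{j-i}^2\le(2j+1)T^{2j}$.

Next suppose that $t\notin[\frac14,\frac34]$. Then $D(t)\ge D(\frac14)>0.13$. By \eqref{eq:w} and \eqref{eq:adm},
\[
w_i\Lambda_i^2\Lambda_{j-i}^2\le256(2j+1)\big(e^{-0.13}\alpha\big)^{2j}\le256(2j+1)T^{2j}.
\]

Finally, $p\le T^{2j}$. Lemmas~\ref{lem:sym} and~\ref{lem:sift} therefore give $M_j(\nu)^4/M_{2j}(\nu)=O(j^4)\,T^{2j}$. Since $j\ge ke^{-2L}$, this contradicts \eqref{eq:lower} for large $k$.
\end{proof}

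\begin{lemma}\label{lem:descent}
Suppose that $k$ is large and $M_k(\pi)\ge(e^{-\gamma}\alpha)^k$. Then there are an admissible $\nu$ and an even $j\in[\frac14ke^{-2L},ke^{-2L})$ such that $M_j(\nu)\ge(0.99\alpha)^j$. They are reached by $O(L^2)$ applications of Lemma~\ref{lem:step}.
\end{lemma}

\begin{proof}
Start from $(\nu_0,j_0)=(\pi,k)$. As long as $j_t\ge ke^{-2L}$, let Lemma~\ref{lem:step} produce $(\nu_{t+1},j_{t+1})$ from $(\nu_t,j_t)$. We check inductively that its hypotheses hold.

Suppose that step $t$ has been reached, and write $u_t=\log(j_t/k)$. Then $\nu_t$ is admissible and $j_t\in[\frac14ke^{-2L},4k]$. For large $k$ we have $(\log4)/j_t\le\gamma$, so \eqref{eq:adm} gives
\begin{equation}\label{eq:V}
-\gamma+ts\le V(\nu_t,j_t)\le\gamma-F(u_t).
\end{equation}
As $F(\log2)>2\gamma$, this forces $j_t\le2k$.

If $u_t\le0$, then $-F(u_t)\le8\gamma|u_t|$, and \eqref{eq:V} gives $|u_t|\ge t/(100L)-\frac14$. If $u_t>0$, then \eqref{eq:V} gives $t\le25L$. In both cases,
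\[
j_t\le3k\,e^{-t/(100L)}.
\]
The same bound holds at all earlier steps, so $j_0+\dots+j_t\le400Lk$. By \eqref{eq:density}, every measure in $\mathcal T(\nu_t,j_t)$ is then admissible. This completes the induction.

The bound on $j_t$ also shows that the process stops after $O(L^2)$ steps. At that time $M_{j_t}(\nu_t)^{1/j_t}\ge\alpha e^{-\gamma+F(u_t)}\ge0.99\alpha$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that the first alternative fails, and take $\nu$ and $j$ from Lemma~\ref{lem:descent}. Let $h=\lceil1/\alpha\rceil$ and $q=(0.99\alpha)^{jh}$. Since $jh\le2ke^{-L}$, we have $q\ge e^{-k/2}$. Draw $y_1,\dots,y_h\sim\nu$ independently, and set
\[
W=\E_{x\sim\nu}\prod_{b=1}^h\ip x{y_b}^j\in[0,1].
\]
By Jensen's inequality, $\E W=\E_x\big(\E_y\ip xy^j\big)^h\ge M_j(\nu)^h\ge q$. Hence $\Pr[W\ge q/2]\ge q/2$.

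By \eqref{eq:adm} at order $2k$ and Markov's inequality, the probability that $|\ip{y_a}{y_b}|>2\alpha$ for some $a\ne b$ is at most $4h^24^{-k}$. For large $k$ this is at most $q/4$. So with probability at least $q/4$, we have both $W\ge q/2$ and $|\ip{y_a}{y_b}|\le2\alpha$ for all $a\ne b$. Fix such points.

For large $k$,
\[
\Pr_{x\sim\nu}\Big[\prod_b|\ip x{y_b}|\ge(0.9\alpha)^h\Big]\ge\frac q2-(0.9\alpha)^{jh}\ge\frac q4.
\]
On this event, the average of the numbers $|\ip x{y_b}|$ is at least $0.9\alpha$. So for some choice of signs, the vector $v=\frac1h\sum_b\pm y_b$ satisfies
\[
\Pr_{x\sim\nu}\big[\ip xv\ge0.9\alpha\big]\ge2^{-h}q/4\ge e^{-k}.
\]
Moreover, $\|v\|^2\le1/h+2\alpha\le3\alpha$. Let $z=v/4$. Whenever $\ip xv\ge0.9\alpha$, we have
\[
\|x-z\|^2\le1-0.45\alpha+\tfrac3{16}\alpha\le1-\alpha/4.
\]
Since $\nu$ is admissible, these points have $\pi$-measure at least $\exp(-1200L^2k-k)\ge\xi$. This is the second alternative.

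It remains to bound the running time. We store each measure as a list of weights. Let $N=\binom{m+6k}{6k}$. To carry out Lemma~\ref{lem:step}, first compute the expectations under $\nu$ of all $N$ monomials of degree at most $6k$. For each $y\in X$, $\ell\le2k$ and $j'\le4k$, these determine $Z_{y,\ell}$ and the expectations under $\nu_{y,\ell}$ of all monomials of degree $j'$. They therefore determine $M_{j'}(\nu_{y,\ell})$, in time $N^2\,\poly(m,k)$. So we can try all candidates. The same computation gives $M_k(\pi)$.

For the last step, draw $y_1,\dots,y_h$, try all $2^h$ signs, and count the points in each resulting ball. Each trial takes time $|X|\,\poly(m,k)$, because $k$ is large in terms of $L$. It succeeds with probability at least $q/4\ge e^{-k}$.
\end{proof}

\section{Applications to Closest Pair and Batch Gaussian KDE}\label{sec:apps}

\subsection{Listing Near Pairs}

We work in the setting of Theorem~\ref{thm:list}, scaled so that $r=1$. Let
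\[
L=C_0\log(c/\eta),\qquad k=2\Big\lceil\frac{\eta\log n}{C_1L^3}\Big\rceil,\qquad\Delta=e^{-2L},\qquad\sigma=\frac{\gamma k}{8\log n}=\Theta\Big(\frac\eta{L^4}\Big),
\]
with $\gamma$ and $\xi$ as in Proposition~\ref{prop:main}. We first choose the absolute constant $C_1$ so large that, for large $n$,
\begin{equation}\label{eq:C1}
\xi^{20L}\ge n^{-\eta/10},\qquad e^{13Lk}\le n^{0.01}.
\end{equation}
We then choose the absolute constant $C_0$ so large that
\begin{equation}\label{eq:C0}
L\ge10,\qquad m/k\le e^L/10,\qquad 1-3e^{-L}\ge e^{-\gamma/4},\qquad 9e^{-L}\le\sigma/4.
\end{equation}
This is possible because $e^L\ge(c/\eta)e^{L/2}$ and $L\ge C_0$. It follows that
\begin{equation}\label{eq:binom}
\binom{m+j}j\le e^{Lj}\qquad\text{for all $j\ge k/2$.}
\end{equation}
As $L$ is a constant and $k\to\infty$, we may assume that $k$ is large in terms of $L$.

Call a pair \emph{close} if its distance is less than $1$, and \emph{near} if its squared distance is at most $1+\Delta$. Call a set of input points \emph{large} if it has at least $n^{1-\eta/4}$ elements. By hypothesis, the fraction of close pairs in a large set is at most $n^{-\eta/2}\le\xi$.

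A \emph{shell} about $z$ is a region $R^2-\Delta<\|x-z\|^2\le R^2$, where $R^2$ is an integer multiple of $\Delta$. Its \emph{excess} is $E=R^2-\frac12$. For a set $S$ in this shell, let $M_k(S;z)$ be the average of $\ip{x-z}{y-z}^k$ over $x,y\in S$. We call $S$ \emph{regular} about $z$ if $M_k(S;z)<(e^{-\gamma}E)^k$.

\begin{lemma}\label{lem:shell}
Let $S$ be a large set in a shell about $z$ with excess $E$. Then $E\ge e^{-L}/2$ and $M_k(S;z)\le4E^k$. In time $O(n^{1.1})$ and with probability $1-n^{-10}$, we can either certify that $S$ is regular, or find $z'$ such that at least $\xi|S|$ points of $S$ satisfy $\|x-z'\|^2\le R^2-E/4$.
\end{lemma}

\begin{proof}
We have $R^2\ge\frac14$, since otherwise all pairs in $S$ would be close. Let $X=(S-z)/R$, with uniform measure $\pi$. Its points have squared norms in $[\frac12,1]$. A pair that is not close has inner product at most $\alpha=E/R^2$ in $X$.

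Suppose that $\alpha<e^{-L}$. Then Fact~\ref{fact:upper}, with $e^{-L}$ in place of $\alpha$, gives $M_k(\pi)\le4e^{-Lk}$. But Fact~\ref{fact:welch} and \eqref{eq:binom} give $M_k(\pi)\ge2^{-k}e^{-Lk/2}$, a contradiction. So $\alpha\ge e^{-L}$. This implies $R^2>\frac12$ and $E\ge e^{-L}/2$.

The bound $M_k(S;z)\le4E^k$ now follows from Fact~\ref{fact:upper}. The last claim is Proposition~\ref{prop:main}, rescaled. Its expected running time is $n^{1.01+o(1)}$ by \eqref{eq:C1} and \eqref{eq:binom}. We restart it whenever it exceeds twice that bound, at most $O(\log n)$ times.
\end{proof}

\begin{lemma}\label{lem:piece}
Let $P'$ be a set of at least $n^{1-\eta/8}$ input points, with diameter at most $10e^L$. In time $O(n^{1.1})$ and with probability $1-O(n^{-10})$, we can find a point $z$ and a large set $A\subseteq P'$ that is regular about $z$, in a shell with $R\le11e^L$.
\end{lemma}

\begin{proof}
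Start with $S=P'$, and let $z$ be any point of $S$. Repeat the following. Replace $S$ by its largest intersection with a shell about $z$, and apply Lemma~\ref{lem:shell}. If $S$ is regular, stop. Otherwise replace $z$ by $z'$, and $S$ by its points in the smaller ball.

The first excess is at most $100e^{2L}$. An excess $E$ is followed by an excess of at most $\frac34E+\Delta\le\frac45E$. While $S$ is large, the excess is at least $e^{-L}/2$. So there can be at most $20L$ rounds with $S$ large.

Each round retains a fraction $\Omega(e^{-4L}\xi)$ of the points, as there are $O(e^{4L})$ shells to choose from. By \eqref{eq:C1}, after $20L$ rounds we would still have $\Omega(n^{1-\eta/8-\eta/10})$ points. Hence $S$ remains large throughout, and the process stops at a regular set.
\end{proof}

\begin{lemma}\label{lem:mm}
Let $P$ be a set of input points with diameter at most $10e^L$, and let $A\subseteq P$ and $z$ be as in Lemma~\ref{lem:piece}. Then all near pairs in $A\times P$ can be listed in time $|A|\,n^{1-\sigma+o(1)}$.
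\end{lemma}

\begin{proof}
Translate so that $z=0$, and split $P$ among the $O(e^{4L})$ shells that it meets. Let $B$ be one part. If $B$ is not large, we check all of $A\times B$ directly, which is fast enough because $\sigma\le\eta/4$.

Suppose that $B$ is large. Let $E_A$ and $E_B$ be the two excesses, and let $\tau=(E_A+E_B)/2$. Lemma~\ref{lem:shell} gives $\tau\ge e^{-L}/2$. By \eqref{eq:C0}, a near pair $(x,y)\in A\times B$ satisfies
\[
\ip xy=\tfrac12\big(\|x\|^2+\|y\|^2-\|x-y\|^2\big)\ge\tau-\tfrac32\Delta\ge\theta,\qquad\text{where }\theta=e^{-\gamma/4}\tau.
\]
On the other hand, \eqref{eq:cs}, the regularity of $A$, and Lemma~\ref{lem:shell} for $B$ give
\begin{equation}\label{eq:cross}
\frac1{|A||B|}\sum_{x\in A,\,y\in B}\ip xy^k\le2\big(e^{-\gamma}E_AE_B\big)^{k/2}\le2\big(e^{-\gamma/2}\tau\big)^k=2n^{-2\sigma}\theta^k.
\end{equation}

Split $A$ and $B$ into groups of size $g=\lceil n^{\sigma/2}\rceil$, with possibly one smaller group in each. For every pair of groups, compute the sum of $\ip xy^k$ over their pairs of points. Expanding into monomials writes all these sums as one matrix product, with inner dimension at most $\binom{m+k}k\le n^{0.01}$. Its two factors can be formed in time $O(n^{1.1})$. Both outer dimensions exceed $\sqrt n$. So Fact~\ref{fact:mm}, applied to blocks with $q=\lceil\sqrt n\rceil$, computes the product in time $|A||B|g^{-2}n^{o(1)}$.

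Since $k$ is even, a pair of groups containing a near pair has sum at least $\theta^k$. By \eqref{eq:cross}, at most $2|A||B|n^{-2\sigma}$ pairs of groups have such a sum. We check each of them directly in time $O(g^2m)$. The total time is $|A||B|n^{-\sigma+o(1)}+O(n^{1.1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We first reduce the diameter, using the hash functions of~\cite{DIIM04}. Draw $\lceil2\log n\rceil$ independent pairs $(a_t,b_t)$, where $a_t$ is a standard Gaussian vector and $b_t$ is uniform in $[0,e^L]$. Put two points in the same bucket if they agree on $\lfloor e^{-L}(\ip{a_t}x+b_t)\rfloor$ for every $t$.

Two points at distance more than $10e^L$ agree for a given $t$ with probability at most $0.08$. So with probability $1-n^{-3}$, every bucket has diameter at most $10e^L$. A near pair agrees for a given $t$ with probability at least $1-2e^{-L}$, and so shares a bucket with probability at least $n^{-9e^{-L}}$. We repeat the hashing $\lceil10n^{9e^{-L}}\log n\rceil$ times. With probability $1-O(1/n)$, all buckets have diameter at most $10e^L$, and every near pair shares a bucket at least once.

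For each bucket $P$, start with $P'=P$. While $|P'|\ge n^{1-\eta/8}$, find $A\subseteq P'$ by Lemma~\ref{lem:piece}, list the near pairs in $A\times P$ by Lemma~\ref{lem:mm}, and remove $A$ from $P'$. At the end, check $P'\times P$ directly. This finds every near pair in $P$.

Within one repetition, the sets $A$ are disjoint and large. There are thus at most $n^{\eta/4}$ of them, and finding them takes time $O(n^{1.3})$. The applications of Lemma~\ref{lem:mm} take total time $n^{2-\sigma+o(1)}$, and the final checks take time $O(mn^{2-\eta/8})$. By \eqref{eq:C0}, all repetitions together take time $O(n^{2-\sigma/2})$. Since $\Delta=(\eta/c)^{2C_0}$, the theorem holds with $C=2C_0$.
\end{proof}

\subsection{Closest Pair}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Following Rabin~\cite{Rab76}, sample $n$ random pairs $i\ne j$, and let $r$ be the least distance among them. If $r=0$, we are done. With probability $1-O(1/n)$, only $O(n\log n)$ pairs are at distance less than $r$. Apply Theorem~\ref{thm:list} with $\eta=\frac12$, and return the closest listed pair with $i\ne j$. This proves the first part.

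For the second part, apply Fact~\ref{fact:jl} with $\zeta=\eps/2$, and then the first part with $c=O(\eps^{-2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contacts}]
Let $r$ be the minimum distance. Only the $n$ pairs $(i,i)$ are at distance less than $r$, so Theorem~\ref{thm:list} applies with $\eta=\frac12$. Its running time bounds the number of pairs that it lists.
\end{proof}

\subsection{Batch Gaussian KDE}

\begin{proof}[Proof of Theorem~\ref{thm:kde}]
For the first part, apply Fact~\ref{fact:jl} with $\zeta=1/(48\beta)$. This maps the points to dimension $c\log n$ with $c=O(\beta^2)$. For the second part, keep the points as they are and set $\zeta=0$. Let $d_{ij}$ denote the resulting squared distances.

Let $h=\lceil\log^2n\rceil$. Sample $h\lceil n^{1/8}\rceil$ random pairs $i\ne j$, and let $t$ be the $h$-th smallest value of $d_{ij}$ among them. By Chernoff bounds, with probability $1-O(1/n)$, at most a fraction $4n^{-1/8}$ of the pairs $i\ne j$ have $d_{ij}<t$, and at least a fraction $\frac14n^{-1/8}$ have $d_{ij}\le t$. The latter implies
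\begin{equation}\label{eq:mu}
\mu\ge\tfrac14n^{-1/8}e^{-t/(1-\zeta)}.
\end{equation}
If $t>0$, list all pairs with $d_{ij}\le t$, using Theorem~\ref{thm:list} with $r=\sqrt t$ and $\eta=\frac1{10}$. If $t=0$, list no pairs.

We claim that every unlisted pair $i\ne j$ has $K[i,j]\le4n^{1/4}\mu$. In all cases, $K[i,j]\le e^{-t/(1+\zeta)}$. By \eqref{eq:mu}, this is at most $4n^{1/8}e^{3\zeta t}\mu$. That proves the claim if $\zeta=0$, or if $t\le2\beta\log n$. In the remaining case, $e^{-t/(1+\zeta)}\le n^{-\beta}\le\mu$.

Compute the contributions to $Kw$ of the diagonal and of the listed pairs exactly, in time $O(m)$ per pair. For each $i$, estimate the remaining contribution from $O(n^{1/2}\delta^{-2}\log n)$ uniformly random indices $j$. By the claim and Hoeffding's inequality, all $n$ estimates have error at most $\delta\mu n$ with probability $1-O(1/n)$. Since $\delta\ge n^{-1/5}$, the sampling takes time $O(mn^{1.9}\log n)$. Adding the time for listing gives the stated bounds.
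\end{proof}

\begin{thebibliography}{CKNS20}
\small

\bibitem[AA22]{AA22} A. Aggarwal and J. Alman. Optimal-degree polynomial approximations for exponentials and Gaussian kernel density estimation. In \emph{CCC}, 2022.

\bibitem[ACW16]{ACW16} J. Alman, T. M. Chan, and R. Williams. Polynomial representations of threshold functions and algorithmic applications. In \emph{FOCS}, 2016.

\bibitem[ACW20]{ACW20} J. Alman, T. M. Chan, and R. Williams. Faster deterministic and Las Vegas algorithms for offline approximate nearest neighbors in high dimensions. In \emph{SODA}, 2020.

\bibitem[AR15]{AR15} A. Andoni and I. Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. In \emph{STOC}, 2015.

\bibitem[AW15]{AW15} J. Alman and R. Williams. Probabilistic polynomials and Hamming nearest neighbors. In \emph{FOCS}, 2015.

\bibitem[AWY15]{AWY15} A. Abboud, R. Williams, and H. Yu. More applications of the polynomial method to algorithm design. In \emph{SODA}, 2015.

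\bibitem[BDKS18]{BDKS18} I. Balla, F. Dr\"axler, P. Keevash, and B. Sudakov. Equiangular lines and spherical codes in Euclidean space. \emph{Invent. Math.}, 211, 2018.

\bibitem[BIMW21]{BIMW21} A. Backurs, P. Indyk, C. Musco, and T. Wagner. Faster kernel matrix algebra via density estimation. In \emph{ICML}, 2021.

\bibitem[BS76]{BS76} J. L. Bentley and M. I. Shamos. Divide-and-conquer in multidimensional space. In \emph{STOC}, 1976.

\bibitem[CKNS20]{CKNS20} M. Charikar, M. Kapralov, N. Nouri, and P. Siminelakis. Kernel density estimation through density constrained near neighbor search. In \emph{FOCS}, 2020.

\bibitem[Cop82]{Cop82} D. Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11(3), 1982.

\bibitem[DIIM04]{DIIM04} M. Datar, N. Immorlica, P. Indyk, and V. S. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

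\bibitem[DKL19]{DKL19} R. David, Karthik C. S., and B. Laekhanukit. On the complexity of closest pair via polar-pair of point-sets. \emph{SIAM J. Discrete Math.}, 33(1), 2019.

\bibitem[HM13]{HM13} A. W. Harrow and A. Montanaro. Testing product states, quantum Merlin-Arthur games and tensor optimization. \emph{J. ACM}, 60(1), 2013.

\bibitem[IM98]{IM98} P. Indyk and R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. In \emph{STOC}, 1998.

\bibitem[JL84]{JL84} W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26, 1984.

\bibitem[KKK18]{KKK18} M. Karppa, P. Kaski, and J. Kohonen. A faster subquadratic algorithm for finding outlier correlations. \emph{ACM Trans. Algorithms}, 14(3), 2018.

\bibitem[KKN26]{KKN26} T. Koana, S. Kumabe, and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

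\bibitem[KL78]{KL78} G. A. Kabatiansky and V. I. Levenshtein. On bounds for packings on a sphere and in space. \emph{Probl. Peredachi Inf.}, 14(1), 1978.

\bibitem[KLM24]{KLM24} Z. Kelley, S. Lovett, and R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. In \emph{STOC}, 2024.

\bibitem[KM20]{KM20} Karthik C. S. and P. Manurangsi. On closest pair in Euclidean metric: monochromatic is as hard as bichromatic. \emph{Combinatorica}, 40, 2020.

\bibitem[KM23]{KM23} Z. Kelley and R. Meka. Strong bounds for 3-progressions. In \emph{FOCS}, 2023.

\bibitem[Rab76]{Rab76} M. O. Rabin. Probabilistic algorithms. In \emph{Algorithms and Complexity}, Academic Press, 1976.

\bibitem[Rub18]{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. In \emph{STOC}, 2018.

\bibitem[SSX25]{SSX25} R. Shah, S. Silwal, and H. Xu. Even faster kernel matrix linear algebra via density estimation. arXiv:2510.02540, 2025.

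\bibitem[Val15]{Val15} G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. \emph{J. ACM}, 62(2), 2015.

\bibitem[Wel74]{Wel74} L. R. Welch. Lower bounds on the maximum cross correlation of signals. \emph{IEEE Trans. Inform. Theory}, 20(3), 1974.

\end{thebibliography}

\end{document}
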